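# The Kadison–Kaplansky conjecture for discrete subgroups of $\mathrm{GL}_3(\mathbb C)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced $C^*$-algebra of a torsion-free discrete subgroup of $\mathrm{GL}_3(\mathbb C)^m$ has no idempotents other than $0$ and $1$, and that its canonical trace is integral on $K_0$. This covers all torsion-free subgroups of $\mathrm{SL}_3(\mathbb Z)$. The main step shows that the trace of a $K_0$-class is determined by its image in the $C^*$-crossed product with the Furstenberg boundary. The proof uses neither cocompactness nor rapid decay.

## 1. Introduction

Let $\tau$ be the canonical trace on $C_r^*\Gamma$. For torsion-free $\Gamma$, the *trace conjecture* asserts that $\tau(K_0(C_r^*\Gamma))=\mathbb Z$. It implies the *Kadison–Kaplansky conjecture*, that $C_r^*\Gamma$ has no nontrivial idempotents. Both follow from surjectivity of the Baum–Connes assembly map $\mu$ [Va, §4].

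**Previous results.** These statements are known for:

- free groups (Pimsner–Voiculescu [PV]) and a-T-menable groups (Higson–Kasparov [HK]), including countable linear groups of degree two [GHW];
- hyperbolic groups (Mineyev–Yu [MY], Puschnigg [Pu1]);
- *cocompact* lattices in $\mathrm{SL}_3(\mathbb R)$ and $\mathrm{SL}_3(\mathbb C)$ (Lafforgue [La1]), and in products of these groups (Chatterji [Ch]).

A counterexample for general torsion-free groups was announced in 2026 [OA].

The standard open case has been $\mathrm{SL}_3(\mathbb Z)$ with its congruence subgroups. Surjectivity of $\mu$ is unknown there [Va, §2]. Lafforgue's method needs rapid decay, which fails [Jo]. Strong property (T) obstructs the other known approaches to surjectivity [La2]. The finitely summable Fredholm modules used in [Pu1] are not available in higher rank [Pu2].

Fuchs [Fu] proposed computing the trace in the crossed product with the Furstenberg boundary. He worked with the smooth algebraic crossed product and obtained the idempotent theorem for the group ring $\mathbb C\Gamma$ of a torsion-free cocompact lattice in $\mathrm{SL}_n(\mathbb C)$. We carry out this strategy for $C^*$-algebras when $n=3$.

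**New results.** An invariant trace on a $\Gamma$-$C^*$-algebra $B$ induces a trace on $B\rtimes_r\Gamma$. We denote both by $\tau$.

**Theorem A.** *Let $\Gamma$ be a discrete subgroup of $\mathrm{GL}_3(\mathbb C)^m$ or $\mathrm{PGL}_3(\mathbb C)^m$. Let $B$ be a separable unital $\Gamma$-$C^*$-algebra with an invariant tracial state $\tau$. Then*
$$\tau\big(K_0(B\rtimes_r\Gamma)\big)=\tau\big(\mu(K_0^{\rm top}(\Gamma;B))\big).$$

**Corollary.** *Let $\Gamma$ be as in Theorem A.*

1. *If $\Gamma$ is torsion-free, then $\tau(K_0(C_r^*\Gamma))=\mathbb Z$, and $C_r^*\Gamma$ has no idempotents other than $0$ and $1$.*
2. *In general, $\tau(K_0(C_r^*\Gamma))$ lies in the ring generated by the numbers $1/|H|$, for finite subgroups $H\le\Gamma$.*
3. $\tau(K_0(C_r^*\mathrm{SL}_3(\mathbb Z)))=\frac1{24}\mathbb Z$.

Part 1 applies to every torsion-free subgroup of $\mathrm{GL}_3(\mathcal O)$, where $\mathcal O$ is the ring of integers of any number field. To my knowledge, it was not known for any non-uniform lattice in a simple Lie group of higher rank. We do not prove the Baum–Connes conjecture for these groups, and we do not treat $n\ge4$.

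Throughout, $G=\mathrm{PGL}_3(\mathbb C)$, $K=\mathrm{PU}(3)$, and $P\le G$ is a Borel subgroup. Theorem A follows from a statement that needs no discreteness.

**Theorem B.** *Let $\rho:\Gamma\to G$ be any homomorphism from a countable group. Let $B$ be a unital $\Gamma$-$C^*$-algebra with an invariant tracial state $\tau$. Then $\tau$ vanishes on the kernel of*
$$K_0(B\rtimes_r\Gamma)\longrightarrow K_0\big((C(G/P)\otimes B)\rtimes_r\Gamma\big).$$

**Method.** We compress a partition of unity on the compactified symmetric space by a projection $p$. From the compressed functions, Section 4 builds an idempotent by a polynomial formula. Its $K$-class is unchanged by homotopies of $p$ in the boundary crossed product. Its Chern character is the sum of a term that computes $\tau(p)$ and an exact term.

The difficulty is that the operators in the exact term need not be trace class. Section 3 shows that they nevertheless carry a trace satisfying Stokes' formula. The restriction to $3\times3$ matrices enters through Lemma 2.1.

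The algebra of Section 4 is modelled on Cuntz's noncommutative simplicial complexes [Cu]. Its dimension reduction is related to that used for Kubo and Kitaev trace formulas [LT]. Section 3 uses Combes–Thomas conjugation and a resolvent expansion in the spirit of Faddeev's three-body equations.

## 2. Two integrals on $G$

Represent $h\in G$ by a matrix of determinant $1$, with singular values $s_1\ge s_2\ge s_3$. Put
$$\kappa(h)=\frac{s_1}{s_3},\qquad w(h)=\frac{s_2}{s_1},\qquad Q(h)=\frac{hh^*}{\operatorname{tr}(hh^*)}\in D,$$
where $D$ is the compact convex set of positive semidefinite matrices of trace $1$.

Let $\nu(h)\in\mathbb P^2$ be an eigenline of $hh^*$ for $s_3^2$. It is unique for almost every $h$. We represent lines by unit vectors and write
$$Q[\nu]=\langle Q\nu,\nu\rangle,\qquad \operatorname{dist}(\nu,\nu')=(1-|\langle\nu,\nu'\rangle|^2)^{1/2}.$$

Write $h=k'\operatorname{diag}(s_1,s_2,s_3)k$ with $k,k'\in\mathrm{SU}(3)$, and set $x=s_2/s_1$, $y=s_3/s_2$. The Haar density is $\prod_{i<j}\sinh^2\log(s_i/s_j)$, so
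$$dh\le C(xy)^{-4}\,\frac{dx}{x}\frac{dy}{y}\,dk\,dk',\qquad \operatorname{vol}\{\kappa\le t\}\le Ct^5. \tag{2.1}$$

For $g\in G$ we have
$$\kappa(g)^{-1}\le \frac{w(hg)}{w(h)}\le\kappa(g),\qquad \|Q(hg)-Q(h)\|\le C_g\,w(h). \tag{2.2}$$
For the second inequality, $h/s_1$ is within $w(h)$ of a rank-one matrix $h_0$ of norm $1$, and $Q(h_0g)=Q(h_0)$. Also, since $|\nu(h)^*h|=s_3$,
$$Q(hg)[\nu(h)]\le \kappa(g)^2/\kappa(h)^2. \tag{2.3}$$

**Lemma 2.1.** *For $c,\eta>0$, both integrals*
$$\int_G w(h)^2\,\mathbf 1\{Q(hg)[\nu(h)]\ge c\}\,dh,$$
$$\int_G w(h)^{2+\eta}w(hg)^2\,\mathbf 1\{\operatorname{dist}(\nu(h),\nu(hg))\ge c\}\,dh$$
*are at most $C_{c,\eta}(1+\log\kappa(g))^3$.*

*Proof.* The integrands do not depend on $k'$, so take $k'=1$ and $\nu(h)=e_3$. Put $M=kg$.

Choose orthonormal eigenvectors of $gg^*$ for its largest and smallest eigenvalues, and let $\xi,\zeta$ be their images under $k$. As $k$ varies, $(\xi,\zeta)$ is a uniformly distributed orthonormal pair. In particular, $(|\xi_i|^2)_i$ and $(|\zeta_i|^2)_i$ are each uniform on the standard simplex. We have
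$$|e_3^*hg|\le s_3\|g\|,\qquad \|hg\|\ge s_i|e_i^*M|\ge s_i\|g\|\,|\xi_i|. \tag{2.4}$$

*First integral.* The condition implies $|e_3^*hg|\ge\sqrt c\,\|hg\|$. By (2.4), $|\xi_1|\le Cxy$ and $|\xi_2|\le Cy$. This event has probability at most $Cx^2y^4$. By (2.3), the condition also forces $xy\ge\sqrt c/\kappa(g)$. Hence, by (2.1), the integral is at most
$$C\iint_{xy\ge\sqrt c/\kappa(g)}\frac{dx}x\frac{dy}y\le C(1+\log\kappa(g))^2 .$$

*Second integral.* Put $\nu'=\nu(hg)$ and suppose $\operatorname{dist}(e_3,\nu')\ge c$. Since $hg(hg)^*\ge s_2(hg)^2(1-\nu'\nu'^*)$, we get $|e_3^*hg|\ge c\,w(hg)\|hg\|$. By (2.4),
$$w(hg)\le\min(1,\,Cxy/|\xi_1|). \tag{2.5}$$

The matrix $H=((hg)^*)^{-1}$ satisfies $HH^*\ge\|H\|^2\nu'\nu'^*$. So its first two rows form a matrix of norm at least $c\|H\|$. Therefore
$$s_3^{-1}|e_3^*(M^*)^{-1}|\le\|H\|\le c^{-1}s_2^{-1}\|g^{-1}\|.$$
The number $|e_3^*(M^*)^{-1}|$ is at least $\|g^{-1}\|\,|\zeta_3|$, and also at least $\|g\|^{-1}$. Thus
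$$|\zeta_3|\le Cy,\qquad y\ge c/\kappa(g). \tag{2.6}$$

Given $\zeta$, the variable $|\xi_1|^2$ is uniform on $[0,r]$, where $r=|\zeta_2|^2+|\zeta_3|^2$. The square of the right side of (2.5) therefore has conditional mean at most $Cx^2y^2(1+\log\frac1{xy})/r$. Moreover,
$$\mathbb E\big[r^{-1}\mathbf 1\{|\zeta_3|\le Cy\}\big]\le 2\int_0^{\min(1,C^2y^2)}\!\!\int_0^1\frac{dt_2\,dt_3}{t_2+t_3}\le C'y^2\Big(1+\log\frac1y\Big).$$
By (2.1) and (2.6), the second integral is at most
$$C\int_{c/\kappa(g)\le y\le1}\int_0^1x^\eta\Big(1+\log\frac1{xy}\Big)^2\frac{dx}x\frac{dy}y\le C(1+\log\kappa(g))^3.\qquad\square$$

## 3. A trace on spanning words

Fix the data of Theorem B. Passing to the quotient of $B$ by the null ideal of $\tau$, we may assume that $\tau$ is faithful. We suppress $\rho$, and let $\Gamma$ act on functions on $G$ by $(g\cdot f)(h)=f(hg)$.

Let $B''$ be the closure of $B$ in the GNS representation of $\tau$. The von Neumann algebra $(L^\infty(G)\bar\otimes B'')\rtimes\Gamma$ has the semifinite trace
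$$\operatorname{Tr}\Big(\sum T_gu_g\Big)=\int_G\tau(T_1(h))\,dh.$$
Write $L^1$ and $L^2$ for its trace-class and Hilbert–Schmidt ideals. For $b=\sum b_gu_g\in B\rtimes_r\Gamma$ and $f,f'\in L^\infty(G)$,
$$\|fbf'\|_2^2=\sum_g\tau(b_g^*b_g)\int_G|f(h)|^2|f'(hg)|^2\,dh. \tag{3.1}$$

Fix a self-adjoint element $a$ of the algebraic crossed product $B[\Gamma]$. The set $\mathcal U=\mathbb C\setminus\operatorname{spec}a$ is connected. Put $R(z)=(z-a)^{-1}$. We use the following terms.

- A *propagator* is a finite product of elements of $B[\Gamma]$ and resolvents $R(z_i)$. Variables may be repeated.
- A *letter* is a function $F\in C^\infty(D)$, acting as $F\circ Q$.
- A *wall function* is a function $k\in L^\infty(G)$ with $|k|\le Cw$.
- A *word* is a finite product of propagators, letters and wall functions.

A word is a function of $z\in\mathcal U^n$. We say that it is in $L^2$ if its Hilbert–Schmidt norm is locally bounded in $z$. It is then holomorphic for that norm, since its pairing with each element of the dense subspace $L^1$ is holomorphic.

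**Lemma 3.1.** *Let $b$ be a propagator, and let $z$ range over a compact subset of $\mathcal U^n$.*

1. *The sum $\sum_g\tau(b_g^*b_g)(1+\log\kappa(g))^3$ is bounded.*
2. *For all small $\eta>0$, we have $w^\eta b=b^{(\eta)}w^\eta$ with $b^{(\eta)}$ uniformly bounded.*
3. *For a letter $F$, the commutator $[F,b]$ is a finite sum of terms $b'kb''$, with $b',b''$ propagators and $k$ a wall function.*

*Proof.* (1) On $\operatorname{spec}a$, the function $t\mapsto(z-t)^{-1}$ agrees with a smooth function on $\mathbb R$. It is therefore approximated by polynomials of degree $N$ with error $O(N^{-j})$ for every $j$, uniformly in $z$. Hence $b$ is within $O(N^{-j})$ in norm of an element supported in $\{\log\kappa\le CN\}$. The operator norm dominates the $\ell^2$-norm of the coefficients, and (1) follows.

(2) For $b\in B[\Gamma]$, take $b^{(\eta)}=\sum b_g\,(w(h)/w(hg))^\eta u_g$. By (2.2), this is bounded and tends to $b$ in norm as $\eta\to0$. For a resolvent, take $(z-a^{(\eta)})^{-1}$. The property passes to products.

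(3) For $b\in B[\Gamma]$ this follows from (2.2). In general, use $[F,R(z)]=R(z)[F,a]R(z)$ and the Leibniz rule. $\square$

For a closed set $S\subset\mathbb P^2$, let $1_S$ be the indicator function of $\{h:\nu(h)\in S\}$. We call $Z$ *separated from $S$* in either of two cases:

- $Z$ is a letter, and $Q[\nu]>0$ for all $Q\in\operatorname{supp}Z$ and $\nu\in S$;
- $Z=k1_{S'}$, where $k$ is a wall function and $S'$ is a closed set disjoint from $S$.

By compactness, $Z$ is then separated from some closed neighbourhood of $S$.

**Lemma 3.2.** *Let $Z$ be separated from $S$. For all words $A$, propagators $b$ and wall functions $k,k'$, the words*
$$k'bk\,1_S\,A\,Z\qquad\text{and}\qquad Z\,A\,1_S\,kbk'$$
*are in $L^2$.*

*Proof.* The second assertion follows from the first by taking adjoints. Restrict $z$ to a compact set. For small $\eta>0$,
$$k'bk=(k'/w^\eta)\,b^{(\eta)}\,(k/w)\,w^{1+\eta}.$$
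So it suffices to prove
$$w^{1+\eta}1_S\,A\,Z\in L^2\quad\text{for every }\eta>0. \tag{3.2}$$
Since $w\le1$, we may take $\eta$ as small as we like. We use induction on the total number $n$ of letters and wall functions in $A$, for all separated pairs $(S,Z)$ at once.

For $n=0$, (3.2) follows from (3.1), Lemma 2.1 and Lemma 3.1(1).

For $n>0$, write $A=bfA'$, where $b$ is a propagator and $f$ is the first letter or wall function.

Suppose $f$ is a wall function. Choose a closed neighbourhood $S_1$ of $S$ from which $Z$ is separated. Then
$$w^{1+\eta}1_S\,bfA'Z=\big(w^{1+\eta}1_S\,bf(1-1_{S_1})\big)A'Z+w1_S\,b^{(\eta)}(f/w)\big(w^{1+\eta}1_{S_1}A'Z\big).$$
The bracket in the first term is in $L^2$ by the case $n=0$. The last bracket is in $L^2$ by induction.

Suppose $f$ is a letter. By Lemma 3.1(3), $bf=fb+\sum b'kb''$. In the term $fb$, the bounded function $f$ commutes with $w^{1+\eta}1_S$, and induction applies to $bA'$. The other terms fall under the case just treated. $\square$

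A list of letters $F_1,\dots,F_m$ is *spanning* if, for every $\nu\in\mathbb P^2$, some $F_i$ satisfies $Q[\nu]>0$ for all $Q\in\operatorname{supp}F_i$. By compactness, we may replace $>0$ by $\ge c$ for a fixed $c>0$. Consequently, for every closed $S$ of sufficiently small diameter, some $F_i$ is separated from $S$. A word is *spanning* if its letters are.

**Proposition 3.3.** *Let $T(z)$ be a spanning word.*

1. *When all $|z_i|$ are large, $T(z)\in L^1$, and its trace is unchanged by cyclic rotation of the factors.*
2. *$T$ is in $L^2$.*
3. *$\operatorname{Tr}T(z)$ extends holomorphically from large $|z_i|$ to all of $\mathcal U^n$.*

*Proof.* (1) Expand the resolvents in Neumann series. The part of degree $N$ in $a$ is a sum of at most $C^{N+1}$ terms. Each is a monomial in the $z_i^{-1}$, of degree at least $N$, times an operator $f\beta u_g$ with $\beta\in B$ and $\|f\|_\infty\|\beta\|\le C^{N+1}$.

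The function $f$ vanishes at $h$ unless $Q(hg_i)\in\operatorname{supp}F_i$ for all $i$, where the $g_i\in\Gamma$ satisfy $\kappa(g_i)\le C^{N+1}$. Apply the spanning condition to $\nu(h)$. By (2.3),
$$\kappa(h)\le c^{-1/2}\max_i\kappa(g_i)\quad\text{on the support of }f. \tag{3.3}$$
By (2.1), the trace norms grow at most exponentially in $N$. So the series converges in trace norm for large $|z_i|$. Cyclicity holds term by term, because $\tau$ is a trace on $B[\Gamma]$ and Haar measure is right invariant.

*A reduction.* We claim that $T$ is a finite sum of spanning words of the form
$$A'XA'',\qquad X=k_1b_1k_2b_2k_3b_3k_4b_4k_5, \tag{3.4}$$
where the $k_i$ are wall functions and the $b_i$ are propagators. Using a partition of unity, assume that all $m$ letters have support of diameter less than $c/2$.

If $\operatorname{supp}F_1$ meets all the other supports, then it consists of positive definite matrices. The indicator function $k$ of the compact set $\operatorname{supp}(F_1\circ Q)$ is then a wall function, and $F_1=F_1k^5$.

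Otherwise, $T$ contains a segment $F_1AF_j$ where $F_1$ and $F_j$ have disjoint supports. Choose a letter $\chi$ equal to $1$ on the first support and $0$ on the second. For every $N$,
$$F_1AF_j=F_1\,(\operatorname{ad}\chi)^N(A)\,F_j.$$
By Lemma 3.1(3), each application of $\operatorname{ad}\chi$ gives a sum of words with the same letters and one more wall function. For $N=5(m+1)$, each resulting word has five wall functions with no letter between them. This proves the claim.

We may now assume that $T$ has the form (3.4). Splitting $k_2$ and $k_5$ into finitely many pieces, we may also assume that $k_2=k_21_S$ and $k_5=k_51_{S'}$, with $S,S'$ closed and as small as we like.

(2) Some letter is separated from $S$. If it lies to the right of $X$, apply Lemma 3.2 to $k_1b_1k_2$. If it lies to the left, apply Lemma 3.2 to $k_2b_2k_3$.

(3) By (1), it suffices to rotate $T$ into a product of two words in $L^2$, since the trace of such a product is holomorphic on $\mathcal U^n$. First rotate $T$ to $XA$, where $A=A''A'$.

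If $S\cap S'=\emptyset$, then $X\in L^2$ by Lemma 3.2 with $Z=k_5$. The word $A$ is spanning, so $A\in L^2$ by (2).

If $S\cap S'\ne\emptyset$, then $S\cup S'$ is small. So $A=A_1FA_2$ with a letter $F$ separated from $S\cup S'$. Choose a letter $F'$, also separated from $S\cup S'$, with $F=FF'$. Rotate to
$$\big(k_4b_4k_5\,A_1F\big)\big(F'A_2k_1b_1\,k_2b_2k_3\,b_3\big).$$
Both factors are in $L^2$ by Lemma 3.2. $\square$

Now assume that $a$ is invertible. Its positive spectral projection is $p=\frac1{2\pi i}\oint R(z)\,dz$. For a spanning list, let $\lambda(F_1,\dots,F_m;z)$ be the holomorphic extension of $\operatorname{Tr}(F_1R(z_1)\cdots F_mR(z_m))$, and define
$$\Lambda(F_1,\dots,F_m)=(2\pi i)^{-m}\oint\!\cdots\!\oint\lambda(F_1,\dots,F_m;z)\,dz_1\cdots dz_m .$$

The map $Q$ is equivariant for left translation and the smooth action $g\cdot Q=gQg^*/\operatorname{tr}(gQg^*)$ on $D$. So a right-invariant complex vector field $\delta$ on $G$ sends letters to letters without enlarging supports.

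**Corollary 3.4.** *On spanning lists, $\Lambda$ has the following properties.*

1. *It is multilinear and cyclically invariant.*
2. $\Lambda(F_1,\dots,F_m,1)=\Lambda(F_1,\dots,F_m)$.
3. $\sum_i\Lambda(F_1,\dots,\delta F_i,\dots,F_m)=0$.
4. *For a concatenation of two spanning lists, $\Lambda(F_1,\dots,F_m)=\operatorname{Tr}(pF_1p\cdots F_mp)$.*
5. *For a single spanning letter, $\Lambda(F)=\tau(p)\int_GF\circ Q$.*

*Moreover, $pF_1p\cdots F_mp\in L^2$ for every spanning list.*

*Proof.* For large $|z_i|$, the function $\lambda$ satisfies (1). It also satisfies (3), term by term in the Neumann series, since $\int_G\delta f=0$ for $f\in C_c^\infty(G)$. Likewise $\lambda(F;z)=\tau(R(z))\int F\circ Q$. These identities persist on the connected set $\mathcal U^m$, which gives (1), (3) and (5).

In the same way, the resolvent identity gives
$$(z'-z_m)\,\lambda(F_1,\dots,F_m,1;z,z')=\lambda(F_1,\dots,F_m;z)-\lambda(F_1,\dots,F_m;z_1,\dots,z_{m-1},z').$$
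Divide by $z'-z_m$ and integrate, with the $z'$-contour slightly outside the $z_m$-contour. This gives (2).

Part (4) and the last assertion follow from Proposition 3.3(2), since the contour integrals converge in Hilbert–Schmidt norm. $\square$

## 4. A universal idempotent

Identify the affine hull of $D$ isometrically with $\mathbb R^8$, for the Hilbert–Schmidt norm, with origin $\frac13\mathrm{Id}$. Choose $0<r<1/3$ so that $[-r,r]^8$ lies in the interior of $D$. Choose a finite set $V\subset D$ and a smooth partition of unity $(\varphi_v)_{v\in V}$ on $D$, with $\varphi_v$ supported in the open $r$-ball about $v$.

Let $\Omega$ be the complex of simplicial cochains of the full simplex on $V$. It has a basis $e_\sigma$, indexed by the nonempty subsets $\sigma\subset V$, with $e_\sigma$ of degree $|\sigma|-1$. The coboundary $de_\sigma$ is a combination of the $e_{\sigma'}$ with $\sigma'\supset\sigma$, and $\sum_ve_v$ is closed. Using the tensor algebra $T(\Omega)$ and graded commutators, define
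$$\mathcal F=T(\Omega)\Big/\Big(\sum_ve_v-1\Big),\qquad N=\mathcal F/[\mathcal F,\mathcal F].$$
Then $\mathcal F$ is a differential graded algebra and $N$ is a complex.

The *hull* of a formal monomial $e_{\sigma_1}\cdots e_{\sigma_m}$ is the convex hull of $\bigcup\sigma_i$ in $\mathbb R^8$. Put
$$C_j=\{y_1=\dots=y_j=0\},\qquad C_j^\pm=C_j\cap\{\pm y_{j+1}\ge0\}.$$
Let $I_j$ and $I_j^\pm$ be the spans in $\mathcal F$ of the monomials whose hulls meet $C_j$ and $C_j^\pm$ respectively. These are differential ideals, with $I_0=\mathcal F$ and $I_j=I_j^++I_j^-$. Let $N_j$ and $N_j^\pm$ be their images in $N$.

**Lemma 4.1.**

1. $I_j^+\cap I_j^-=I_{j+1}$.
2. *$N_j^+\cap N_j^-=N_{j+1}$ in positive degrees, and in all degrees if $j=0$.*
3. *Let $L$ be a function on the formal monomials of degree $8$ whose hull contains $0$. Suppose that $L$ is invariant under cyclic rotation with Koszul signs, and that $L(M)=\sum_vL(Me_v)$ for each such monomial $M$. Then $L$ defines a linear functional on the degree $8$ part of $N_8$.*

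*Proof.* For each $v\in V$, the algebra $\mathcal F$ is free on the $e_\sigma$ with $\sigma\ne\{v\}$. Given $x\in\mathcal F$, expand $x$ in these generators and multiply on the left by $e_v$. Call the resulting formal sum of monomials the *$v$-expansion* of $x$. It depends only on $x$.

The $v$-expansion is obtained from any expression for $x$ by multiplying by $e_v$, and then substituting $1-\sum_{v'\ne v}e_{v'}$ for each later occurrence of $e_v$. Because of the leading $e_v$, no substitution shrinks a hull.

(1) Let $x\in I_j^+\cap I_j^-$. Every monomial in its $v$-expansion has a hull that meets both $C_j^+$ and $C_j^-$. By convexity, that hull meets $C_{j+1}$. Hence $x=\sum_ve_vx\in I_{j+1}$. The other inclusion is clear.

(2) The positive-degree part of $\mathcal F$ is $\bigoplus_{k\ge1}\mathcal F^0\otimes(\Omega^{>0}\otimes\mathcal F^0)^{\otimes k}$. Define $\Pi(r_0\beta_1r_1\cdots\beta_kr_k)$ to be the average of the $k$ signed cyclic permutations of the blocks in
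$$(\beta_1r_1)\cdots(\beta_{k-1}r_{k-1})(\beta_kr_kr_0).$$
The linear map $\Pi$ kills graded commutators. It sends each monomial to an average of its signed rotations. So it preserves all our ideals and does not change classes in $N$.

If $x^\pm\in I_j^\pm$ have positive degree and the same class in $N$, then $\Pi x^+=\Pi x^-$. This element lies in $I_{j+1}$ by (1).

For $j=0$, the Chinese remainder theorem gives $\mathcal F/I_1\cong\mathcal F/I_0^+\times\mathcal F/I_0^-$. Passing to commutator quotients proves the claim in all degrees.

(3) The hypotheses allow us to insert $\sum_ve_v$ anywhere in a monomial whose hull contains $0$. So the substitutions above preserve the value of $L$. The value of $L$ on an expression for $x\in I_8$ is therefore the sum of its values on the $v$-expansions of $x$. Thus $L$ is well defined on $I_8$. It satisfies $L=L\circ\Pi$, so it vanishes on $I_8\cap[\mathcal F,\mathcal F]$. $\square$

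We define cocycles $\omega_j\in\Omega^j$ that involve only simplices whose hulls meet $C_j$. Start with $\omega_0=\sum_ve_v$. Given $\omega_j$, write $\omega_j=\omega_j^++\omega_j^-$, where $\omega_j^\pm$ involves only simplices whose hulls meet $C_j^\pm$. Put
$$\omega_{j+1}=d\omega_j^+=-d\omega_j^-.$$
The hull of each simplex in $\omega_{j+1}$ meets both $C_j^\pm$, hence $C_{j+1}$.

We now adjoin commuting Laurent variables $t_1,\dots,t_j$ and their differentials. Integration over the unit torus $\mathbb T^j$ commutes with $d$ up to sign.

**Proposition 4.2.** *For $0\le j\le8$ there are an idempotent matrix $E_j$ over $\mathcal F^0[t_1^{\pm1},\dots,t_j^{\pm1}]$, a constant diagonal projection $\varepsilon_j$, a number $c_j\ne0$ and an element $\eta_j\in N_j$ of degree $j-1$, such that $E_j\equiv\varepsilon_j$ modulo $I_j$ and*
$$\int_{\mathbb T^j}\operatorname{tr}E_j(dE_j)^{2j}=c_j\omega_j+d\eta_j\quad\text{in }N.$$

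*Proof.* Take $E_0=1$, $\varepsilon_0=0$, $c_0=1$ and $\eta_0=0$.

Given $E_j$, write $E_j-\varepsilon_j=x^++x^-$, where $x^\pm$ has coefficients in $I_j^\pm$. Put $f=\varepsilon_j+x^+$. Then
$$f\equiv\varepsilon_j\pmod{I_j^+},\qquad f\equiv E_j\pmod{I_j^-}.$$
With $t=t_{j+1}$, set $u=1+(t-1)f$, $u'=1+(t^{-1}-1)f$, and
$$W=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-u'&1\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Put $\varepsilon_{j+1}=\operatorname{diag}(1,0)$ and $E_{j+1}=W\varepsilon_{j+1}W^{-1}$.

Modulo either ideal $I_j^\pm$, the matrix $f$ is idempotent, so $u'=u^{-1}$ and $W=\operatorname{diag}(u,u^{-1})$. By Lemma 4.1(1), $E_{j+1}\equiv\varepsilon_{j+1}$ modulo $I_{j+1}$.

Let $A=\varepsilon_{j+1}W^{-1}dW\,\varepsilon_{j+1}$. The Chern–Simons formula, which holds in any differential graded algebra modulo graded commutators, gives
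$$\operatorname{tr}E_{j+1}(dE_{j+1})^{2j+2}=\operatorname{tr}(dA+A^2)^{j+1}=d\,\mathrm{cs},$$
$$\mathrm{cs}=(j+1)\int_0^1\operatorname{tr}A(s\,dA+s^2A^2)^j\,ds.$$
Put $\alpha=\int_{\mathbb T^{j+1}}\mathrm{cs}$. This is an element of $N$ of degree $j$.

Modulo either ideal $I_j^\pm$ we have
$$A=u^{-1}du=f\,\frac{dt}t+(t-1)u^{-1}df,\qquad dA=-A^2 .$$
So $\mathrm{cs}$ is a nonzero multiple of $\operatorname{tr}A^{2j+1}$. Since $(u^{-1}df)^2=t^{-1}(df)^2$, the part of this trace containing $dt$ is
$$(2j+1)\,\frac{(t-1)^{2j}}{t^{j+1}}\,dt\;\operatorname{tr}f(df)^{2j}.$$
The scalar factor has residue $(2j+1)(-1)^j\binom{2j}j\ne0$. Hence, for a constant $c\ne0$ depending only on $j$,
$$\alpha\equiv c\int_{\mathbb T^j}\operatorname{tr}f(df)^{2j}\pmod{N_j^\pm}.$$

Modulo $N_j^+$ the right side is zero, because $d\varepsilon_j=0$ and $\varepsilon_0=0$. Modulo $N_j^-$ it is $c(c_j\omega_j^++d\eta_j^+)$, where $\eta_j=\eta_j^++\eta_j^-$ with $\eta_j^\pm\in N_j^\pm$. By Lemma 4.1(2),
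$$\alpha-c(c_j\omega_j^++d\eta_j^+)\in N_j^+\cap N_j^-=N_{j+1}.$$
Applying $d$ completes the induction, with $c_{j+1}=\pm cc_j$. $\square$

## 5. Proof of Theorem B

### Step 1. A homotopy-invariant index

Put
$$\mathcal A=(C_b(G)\otimes B)\rtimes_r\Gamma,\qquad \mathcal J=(C_0(G)\otimes B)\rtimes_r\Gamma.$$
A projection $q\in\mathcal A$ defines a unital homomorphism $\pi_q:\mathcal F^0\to q\mathcal Aq$ by $e_v\mapsto q\varphi_vq$.

Suppose that the convex hull of $V'\subset V$ contains the origin $\frac13\mathrm{Id}$. For every $\nu$, some $v\in V'$ has $v[\nu]\ge1/3>r$. Thus
$$(\varphi_v)_{v\in V'}\ \text{ is spanning.} \tag{5.1}$$
A product of spanning letters and elements of the algebraic crossed product has compactly supported coefficients, as in (3.3). By approximation, $\pi_q$ maps $I_8\cap\mathcal F^0$ into $\mathcal J$. Hence
$$\hat E(q)=\pi_q(E_8)+\varepsilon_8(1-q)$$
is an idempotent matrix over the unitization of $C(\mathbb T^8,\mathcal J)$. It depends continuously on $q$. Therefore
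$$\operatorname{ind}(q)=[\hat E(q)]-[\varepsilon_8]\in K_0(C(\mathbb T^8,\mathcal J))$$
is invariant under homotopies of $q$ in $\mathcal A$.

### Step 2. A cyclic cocycle

Let $\delta_1,\dots,\delta_8$ be a basis of right-invariant holomorphic vector fields on $G$. Let $\theta^1,\dots,\theta^8$ be the dual forms, and put $\Theta=\theta^1\cdots\theta^8$. Since the Lie algebra is unimodular, $\Theta$ is bi-invariant and $\partial\theta^J=0$ for $|J|=7$.

With the norm $\|\cdot\|+\|\cdot\|_2$, the algebra $\mathcal J_2=\mathcal J\cap L^2$ is a dense Banach ideal in $\mathcal J$. The group $G\times\mathbb T^8$ acts on $C(\mathbb T^8,\mathcal J_2)$ by left translations, isometrically and strongly continuously. The smooth vectors form a dense subalgebra $\mathfrak B$ of $C(\mathbb T^8,\mathcal J)$ that is closed under holomorphic functional calculus. So $\mathfrak B$ has the same $K_0$ as $C(\mathbb T^8,\mathcal J)$.

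On $\mathfrak B$-valued forms in the $\theta^i$ and $dt_i/t_i$, use the differential $d=\partial+d_{\mathbb T^8}$. Define
$$\Phi(T_0,\dots,T_{16})=\int_{\mathbb T^8}\operatorname{Tr}\big(\text{coefficient of }\Theta\text{ in }T_0\,dT_1\cdots dT_{16}\big).$$
Since $\operatorname{Tr}$ is invariant and the Lie algebra is unimodular, $\Phi$ is a cyclic cocycle. It defines a homomorphism $\Phi_*:K_0(C(\mathbb T^8,\mathcal J))\to\mathbb C$, obtained by applying the same integral to $\operatorname{tr}E(dE)^{16}$ [Co, Ch. III].

### Step 3. The index computes the trace

Let $p$ be the positive spectral projection of a self-adjoint $a\in B[\Gamma]$ that is invertible in $B\rtimes_r\Gamma$. We claim that
$$\Phi_*(\operatorname{ind}p)=c'\,\tau(p),\qquad\text{with }c'\ne0\text{ independent of }p. \tag{5.2}$$

The Whitney map
$$\operatorname{Wh}(e_{\{v_0,\dots,v_k\}})=k!\sum_i(-1)^i\varphi_{v_i}\,d\varphi_{v_0}\cdots\widehat{d\varphi_{v_i}}\cdots d\varphi_{v_k}$$
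is a chain map from $\Omega$ to forms on $D$, and $\operatorname{Wh}(\omega_0)=1$. Let $\psi(e_\sigma)$ be the $(k,0)$-component of $Q^*\operatorname{Wh}(e_\sigma)$. Then $\psi d=\partial\psi$, and
$$\psi(e_\sigma)=\sum_JF_{\sigma,J}\,\theta^J,$$
where the $F_{\sigma,J}$ are letters supported in $\bigcap_{v\in\sigma}\operatorname{supp}\varphi_v$.

For a monomial of degree $8$ whose hull contains $0$, define $L$ by
$$L(e_{\sigma_1}\cdots e_{\sigma_m})\,\Theta=\sum_{J_1,\dots,J_m}\Lambda(F_{\sigma_1,J_1},\dots,F_{\sigma_m,J_m})\,\theta^{J_1}\cdots\theta^{J_m}.$$
All these lists are spanning, by (5.1). By Corollary 3.4(1),(2) and Lemma 4.1(3), $L$ is a functional on $N_8$ in degree $8$. By Corollary 3.4(3) and the identity $\partial\theta^J=0$ for $|J|=7$, we have $L(d\eta_8)=0$.

Since $p$ is fixed by left translations, $\pi_p$ extends to a homomorphism of differential graded algebras by $e_\sigma\mapsto p\psi(e_\sigma)p$. For a spanning list, $pF_1p\cdots F_mp$ is smooth in operator norm under $G$. It and all its derivatives lie in $\mathcal J_2$, by Corollary 3.4 and Step 1. The fundamental theorem of calculus along one-parameter subgroups then shows that it is a smooth vector of $\mathcal J_2$. So $\hat E(p)-\varepsilon_8$ has entries in $\mathfrak B$.

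We have $\hat E(p)(d\hat E(p))^{16}=\pi_p(E_8(dE_8)^{16})$, and $E_8(dE_8)^{16}$ has coefficients in $I_8\cdot I_8$. Corollary 3.4(4) and Proposition 4.2 give
$$\Phi_*(\operatorname{ind}p)=\pm L\Big(\int_{\mathbb T^8}\operatorname{tr}E_8(dE_8)^{16}\Big)=\pm c_8\,L(\omega_8).$$

The cochain $\omega_8$ is a combination of single generators, and $\Theta\wedge\bar\Theta$ is a nonzero multiple of Haar measure. By Corollary 3.4(5), $L(\omega_8)$ is a fixed nonzero multiple of
$$\tau(p)\int_GQ^*\operatorname{Wh}(\omega_8)\wedge\bar\Theta=\pm\,\tau(p)\int_D\operatorname{Wh}(\omega_8)\int_K\bar\Theta .$$
Here we integrated over the fibres $hK$ of $Q$, which maps $G$ onto the interior of $D$. The integral over $K$ is nonzero, because $K$ is a real form of $G$.

It remains to show that $\int_D\operatorname{Wh}(\omega_8)=\pm1$. The form $\operatorname{Wh}(\omega_j^\pm)$ is supported at distance less than $r$ from $C_j^\pm$. We show by induction that $\operatorname{Wh}(\omega_j)$ has integral $\pm1$ over each slice $[-r,r]^j\times\{y\}$ of the cube $[-r,r]^8$.

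This is clear for $j=0$. For the inductive step, apply Stokes' theorem to $d\operatorname{Wh}(\omega_j^+)$ on a $(j+1)$-dimensional slice. The form $\operatorname{Wh}(\omega_j^+)$ vanishes on every face except $y_{j+1}=r$, and on that face it equals $\operatorname{Wh}(\omega_j)$. This completes the induction. Since $\operatorname{Wh}(\omega_8)$ is supported in the cube, (5.2) follows.

### Step 4. Conclusion

Let $[p]-[p']$ lie in the kernel in Theorem B. After adding trivial summands and replacing $B$ by a matrix algebra over $B$, we may assume that $p,p'\in B\rtimes_r\Gamma$ are homotopic in $(C(G/P)\otimes B)\rtimes_r\Gamma$. After a small perturbation, both are spectral projections as in Step 3.

The map $h\mapsto h^{-1}P$ induces a $\Gamma$-equivariant embedding $C(G/P)\subset C_b(G)$. So $p$ and $p'$ are homotopic in $\mathcal A$. Step 1 gives $\operatorname{ind}p=\operatorname{ind}p'$, and (5.2) gives $\tau(p)=\tau(p')$. $\square$

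## 6. Proof of Theorem A and the Corollary

We use three standard facts.

- **(a)** Kasparov's element $\gamma\in KK^G(\mathbb C,\mathbb C)$ factors through $C_0(T^*X)$, where $X=G/K$ [Ka, §5].
- **(b)** Its restriction to the connected solvable group $P$ is $1$. Consequently $\gamma\otimes1=1$ in $KK^G(C(G/P),C(G/P))$ [Ka, 3.6 and 5.9].
- **(c)** The assembly map is natural for $KK^\Gamma$, and is an isomorphism for proper coefficient algebras [GHT].

The homomorphism $\mathrm{GL}_3(\mathbb C)\to G^2$, $g\mapsto([g],[\operatorname{diag}(\det g,1,1)])$, is proper. So in both cases of Theorem A there are homomorphisms $\rho_1,\dots,\rho_l:\Gamma\to G$ through which $\Gamma$ acts properly on $X^l$.

The class $\gamma_i=\rho_i^*\gamma$ acts on $K_0(B\rtimes_r\Gamma)$, naturally in $B$. By (b), for every $x$ the class $x-\gamma_ix$ lies in the kernel in Theorem B for $\rho_i$. Hence $\tau(\gamma_ix)=\tau(x)$. Iterating,
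$$\tau(x)=\tau(\gamma_1\cdots\gamma_l\,x).$$
By (a), the product $\gamma_1\cdots\gamma_l$ factors through the proper $\Gamma$-algebra $C_0((T^*X)^l)$. By (c), $\gamma_1\cdots\gamma_lx$ lies in the image of $\mu$. This proves Theorem A. $\square$

For the Corollary, take $B=\mathbb C$.

1. For torsion-free $\Gamma$, Atiyah's $L^2$-index theorem gives $\tau(\operatorname{im}\mu)=\mathbb Z$ [Va, §4.1]. Every idempotent is similar to a projection, and $\tau$ is faithful. So the only idempotents are $0$ and $1$.

2. Lück proved this inclusion for $\tau(\operatorname{im}\mu)$ [Lü, Theorem 0.3].

3. For $\mathrm{SL}_3(\mathbb Z)$, the Bredon homology of the universal proper space with representation-ring coefficients is concentrated in degree zero [SG]. So $K_0^{\rm top}$ is generated by representations $\pi$ of finite subgroups $H$, and these have trace $\dim\pi/|H|$. The orders $|H|$ divide $24$, and the rotation group of the cube has order $24$. $\square$
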